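\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\dif}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\HH}{\mathcal H}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Dom}{\operatorname{Dom}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\title{Dimension-free Riesz transforms on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\Delta=-\sum_jX_j^2$ be a sub-Laplacian on a nilpotent Lie group of step $s$, and let $\nabla=(X_1,\dots,X_n)$. We prove that
\[
 \|\nabla^kf\|_p\simeq\|\Delta^{k/2}f\|_p,\qquad k\ge1,\quad 1<p<\infty,
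\]
with constants depending only on $p$, $k$ and $s$. This extends Stein's dimension-free theorem from $\R^n$ to all nilpotent groups. The proof also gives dimension-free Riesz transform estimates for every magnetic Schr\"odinger operator with polynomial coefficients and nonnegative potential. For $p>2$ the step is the only obstruction: the left-invariant metrics on a family of simply connected nilpotent groups have uniformly bounded Riesz transforms if and only if the steps are bounded. Gradient domination for the heat semigroup cannot give these results, since its constant is unbounded already in step two.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected nilpotent Lie group of step at most $s$, with Lie algebra $\g$. Suppose that $G$ acts smoothly on the right on a manifold $M$ and preserves a smooth positive measure $\mu$. The main example is $M=G$ with Haar measure. Nilmanifolds and Grushin spaces are other examples. We regard elements $X_1,\dots,X_n$ of $\g$ as vector fields on $M$ and set
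\[
 \Delta=-\sum_{j=1}^nX_j^2,\qquad
 |\nabla^kf|=\Big(\sum_{i_1,\dots,i_k=1}^n|X_{i_1}\cdots X_{i_k}f|^2\Big)^{1/2}.
\]
The norm of $L^p(M,\mu)$ is denoted by $\|\cdot\|_p$. If $M=G$ and the $X_j$ span $\g$, then $\Delta$ is the Laplace--Beltrami operator of a complete left-invariant metric, and $|\nabla f|$ is the length of the Riemannian gradient.

For $G=\R^n$, Stein \cite{Stein83} discovered that the Riesz transform estimate
\begin{equation}\label{eq:R}
 \|\nabla f\|_p\le C\|\Delta^{1/2}f\|_p,\qquad f\in C_c^\infty(M),
\end{equation}
holds for $1<p<\infty$ with a constant independent of $n$. Bakry \cite{Bakry} obtained the same conclusion under nonnegative Ricci curvature. Recently Chen, Duong, Li and Yan \cite{CDLY} confirmed a conjecture of Coulhon and Duong \cite{CD}. They proved \eqref{eq:R} for $p>2$, with $C=C_{p,C_0}$, on every complete Riemannian manifold on which
\begin{equation}\label{eq:GE}
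 |\nabla e^{-t\Delta}f|^2\le C_0\,e^{-t\Delta}(|\nabla f|^2),\qquad f\in C_c^\infty(M),\quad t>0.
\end{equation}

Nilpotent groups are the basic examples where \eqref{eq:GE} holds although the curvature is not nonnegative \cite{DM,Melcher}. The constant $C_0$ obtained there depends on the group. Coulhon, M\"uller and Zienkiewicz \cite{CMZ} extended Stein's theorem to the Heisenberg groups in 1996. To our knowledge, the extension to general nilpotent groups has remained open for $p>2$, even in step two. We prove it in every step and for Riesz transforms of every order.

\begin{theorem}\label{thm:main}
For $1<p<\infty$ and integers $k,s\ge1$ there is a constant $C_{p,k,s}$ such that, for all $G$, $M$ and $X_1,\dots,X_n$ as above,
\[
 C_{p,k,s}^{-1}\|\Delta^{k/2}f\|_p\le\|\nabla^kf\|_p\le C_{p,k,s}\|\Delta^{k/2}f\|_p,
 \qquad f\in C_c^\infty(M).
\]
\end{theorem}

The same argument applies to Schr\"odinger operators.

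\begin{theorem}\label{thm:schr}
Let $P_1,\dots,P_n$ and $V$ be real polynomials on $\R^n$ of degree at most $d$, with $V\ge0$. Put $X_j=\partial_j-iP_j$ and $L=-\sum_jX_j^2+V$, and define $|\nabla^kf|$ using these $X_j$. For $1<p<\infty$ and $k\ge1$,
\[
 \|\nabla^kf\|_p+\|V^{k/2}f\|_p\le C_{p,k,d}\|L^{k/2}f\|_p,\qquad f\in C_c^\infty(\R^n).
\]
\end{theorem}

Our last result shows that the step is the right parameter, and that Theorem~\ref{thm:main} does not follow from the criterion \eqref{eq:GE}.

\begin{theorem}\label{thm:sharp}
\textup{(a)} Let $2<p<\infty$, and let $\mathcal G$ be a family of simply connected nilpotent Lie groups. Then \eqref{eq:R} holds with one constant for all left-invariant Riemannian metrics on all $G\in\mathcal G$ if and only if the steps of the groups in $\mathcal G$ are bounded.

\textup{(b)} There is no constant $C_0$ for which \eqref{eq:GE} holds for all left-invariant Riemannian metrics on all groups of step two.
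\end{theorem}

\medskip
\noindent\textit{Remark.}
For $1<p\le2$ the constant in \eqref{eq:R} does not even depend on the step. This follows from the universal weak type $(1,1)$ estimates proved by Ouyang, Spector and Stockdale \cite{OSS} on $\R^n$, by Mao, Wang and Zhang \cite{MWZ} on stratified groups, and by Chen, Jiang, Li and Li \cite{CJLL} on complete manifolds. Ouhabaz \cite{Ouhabaz} treats magnetic Schr\"odinger operators. By Theorem~\ref{thm:sharp}(a), this universality stops at $p=2$. We do not determine the optimal growth of $C_{p,k,s}$ in $p$ or $s$.

\medskip
Here is how these theorems relate to earlier work. On a fixed group the estimates of Theorem~\ref{thm:main} are classical. See Folland \cite{Folland} for stratified groups, and Lohou\'e and Varopoulos \cite{LV} and ter Elst, Robinson and Sikora \cite{ERS} for general nilpotent groups. Transference from the free nilpotent group gives constants depending on $p$, $k$, $s$ and $n$. The problem is to remove $n$.

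The first-order theorem of \cite{CMZ} was extended to groups of Heisenberg type by Lust-Piquard \cite{LP} and Barbas \cite{Barbas}, with constants depending on the dimension of the centre. These proofs use explicit formulas for the heat kernel, which are unavailable in higher step. For Schr\"odinger operators, dimension-free estimates in the full range of $p$ were proved for the harmonic oscillator in \cite{HRST}. Urban and Zienkiewicz \cite{UZ} proved such estimates for polynomial potentials satisfying a condition of Fefferman. Theorem~\ref{thm:schr} needs no such condition and allows magnetic fields.

Our proof uses no heat kernel estimate. Its main part, in Section~\ref{sec:bernstein}, is a dimension-free $L^2$ estimate for derivatives of arbitrarily high order. Commuting derivatives with $\Delta$ produces sums over repeated indices, and estimating these sums term by term costs powers of $n$. We therefore estimate all such sums at once. An algebraic identity separates one commutator from the rest of a product. Randomization then places that commutator in a group with at most $s$ generators. The resulting recursion involves derivatives of higher order than the one being estimated, and we close it by treating all orders simultaneously. Section~\ref{sec:riesz} converts high regularity in $L^2$ into estimates in $L^p$. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}.

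Several tools are borrowed. Differentiation in a Gaussian direction, followed by the Hilbert transform, is Pisier's method \cite{Pisier}. The control of a commutator by a product of flows is due to H\"ormander \cite{Hormander}. The factorial bounds in Section~\ref{sec:bernstein} are of the Gevrey type studied, in fixed dimension, by Derridj and Zuily \cite{DZ}. Interpolation through imaginary powers is a standard device for Riesz transforms; see, for instance, \cite{ABA}.

\section{A Bernstein inequality for products of commutators}\label{sec:bernstein}

\subsection{Words}
Let $\pi$ be a strongly continuous unitary representation of $G$ on a Hilbert space $\HH$, with space of smooth vectors $\HH^\infty$. We identify $Y\in\g$ with the skew-symmetric operator $\dif\pi(Y)$ on $\HH^\infty$ and write $e^{tY}=\pi(\exp tY)$. Fix $X_0,X_1,\dots,X_n\in\g$ such that
\begin{equation}\label{eq:span}
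 X_1,\dots,X_n\ \text{span}\ \g,\qquad V:=-iX_0\ge0.
\end{equation}
The choice $X_0=0$ is allowed. The spanning assumption is used only qualitatively, and it is removed in Section~\ref{sec:test}. Put
\[
 L=-\sum_{j=1}^nX_j^2+V.
\]
This operator is symmetric and strongly elliptic. Hence it is essentially self-adjoint on $\HH^\infty$, and its closure satisfies $e^{-tL}\HH\subset\HH^\infty$ for $t>0$; see \cite{NS} and \cite[Chapter~I]{Robinson}. In particular, the range $\HH_\lambda$ of $\one_{[0,\lambda]}(L)$ is contained in $\HH^\infty$.

By a \emph{commutator} we mean an iterated Lie bracket of one or more letters, with any arrangement of brackets. Each letter is either $X_0$ or an indexed letter $X_j$, where the index symbol $j$ ranges over $\{1,\dots,n\}$. Let $u=(u_1,\dots,u_n)\in(\HH^\infty)^n$. A \emph{word of length $k\ge0$ in $u$} is an expression
\[
 Y^1Y^2\cdots Y^ku_l,
\]
where $Y^1,\dots,Y^k$ are commutators and every index symbol, including $l$, occurs once or twice in the whole expression. Symbols occurring twice are summed. The others are free. Thus a word is a family $v=(v_K)$ of smooth vectors, where $K$ lists the free indices, and we set $\|v\|^2=\sum_K\|v_K\|^2$. Its \emph{weight} is the number of indexed letters plus twice the number of letters $X_0$. For example,
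\[
 v_{jm}=\sum_{r,l}[X_r,[X_r,X_j]]\,X_l\,[X_0,X_m]\,u_l
\]
has length $3$ and weight $7$. Expressions involving a single vector $f$ are included by taking $u=(f,0,\dots,0)$ and leaving its index free.

The aim of this section is the following estimate.

\begin{proposition}\label{prop:bernstein}
Let $\lambda>0$ and $u\in(\HH_\lambda)^n$. Every word $v$ in $u$ of length $k$ and weight $w$ satisfies
\[
 \|v\|\le C_s^k(k!)^{2s}\lambda^{w/2}\|u\|.
\]
\end{proposition}

Replacing $X_j$ by $\lambda^{-1/2}X_j$ for $j\ge1$, and $X_0$ by $\lambda^{-1}X_0$, we may take $\lambda=1$. We may also assume $\HH_1\ne\{0\}$. Let $\mathcal W_k$ be the set of all words of length at most $k$ in vectors $u\in(\HH_1)^n$ with $\|u\|\le1$. Define
\[
 a_k=\sup_{v\in\mathcal W_k}\|v\|,\qquad
 b_k=\sup_Y\sup_{v\in\mathcal W_k}\Big(\sum_{I,K}\|Y_Iv_K\|^2\Big)^{1/2}.
\]
Here $Y=(Y_I)$ is a commutator in which each symbol occurs at most twice, its repeated symbols are summed, and $I$ lists its free indices. It shares no symbol with $v$.

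Commutators with more than $s$ letters vanish. Hence, up to renaming symbols, only finitely many expressions contribute to $a_k$. Each defines a bounded operator on $(\HH_1)^n$ by the closed graph theorem. Therefore
\[
 1=a_0\le a_1\le a_2\le\cdots,\qquad b_k\le a_{k+1}<\infty.
\]

\subsection{Two algebraic estimates}
For a finite family $v=(v_K)$ of smooth vectors, put
\[
 \mathcal E(v)^2=\sum_K\langle Lv_K,v_K\rangle
 =\sum_K\sum_{j=1}^n\|X_jv_K\|^2+\sum_K\|V^{1/2}v_K\|^2 .
\]

\begin{lemma}\label{lem:energy}
If $v\in\mathcal W_k$, then $\mathcal E(v)\le3(k+1)a_k$.
\end{lemma}

\begin{proof}
Write $v=Tu$, where $T$ is a matrix with entries in the enveloping algebra of $\g$. Since $[X^2,T]=2X[X,T]-[X,[X,T]]$,
\[
 Lv=TLu-2\sum_jX_j[X_j,T]u+\sum_j[X_j,[X_j,T]]u-i[X_0,T]u .
\]
We have $Lu\in(\HH_1)^n$ and $\|Lu\|\le1$, so $TLu\in\mathcal W_k$. The bracket of a letter with a commutator is again a commutator. By the Leibniz rule, $[X_j,T]u$, with $j$ free, is therefore a sum of at most $k$ members of $\mathcal W_k$. The same holds for $[X_0,T]u$. Likewise $\sum_j[X_j,[X_j,T]]u$ is a sum of at most $k^2$ members of $\mathcal W_k$.

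Pair the identity with $v$, and move the outer $X_j$ in the second term onto $v$. This gives
\[
 \mathcal E(v)^2\le(1+k^2+k)a_k^2+2ka_k\,\mathcal E(v).
\]
Hence $\mathcal E(v)\le(k+1)a_k+2ka_k$.
\end{proof}

The next lemma removes the summations that join the first commutator to the rest of a word.

\begin{lemma}\label{lem:decouple}
For every $k\ge0$, we have $a_{k+1}\le a_k+b_k$.
\end{lemma}

\begin{proof}
A member of $\mathcal W_{k+1}$ of positive length has the form
\[
 z_{IK}=\sum_JY_{IJ}v_{JK}.
\]
Here $Y$ is the first commutator with its own repeated symbols summed, $J$ lists the symbols that it shares with the rest of the word, and $v=(v_{JK})\in\mathcal W_k$. For $A,B\in\g$ and $x,y\in\HH^\infty$, skew-symmetry gives
\[
 \langle Ax,By\rangle=\langle Bx,Ay\rangle+\langle[A,B]x,y\rangle .
\]
We expand $\|z\|^2$ and use this with $A=Y_{IJ}$ and $B=Y_{IJ'}$. The result is
\[
 \|z\|^2=\sum_{I,J,J',K}\langle Y_{IJ'}v_{JK},Y_{IJ}v_{J'K}\rangle
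 +\sum_{J',K}\Big\langle\sum_{I,J}[Y_{IJ},Y_{IJ'}]v_{JK},\,v_{J'K}\Big\rangle .
\]
By Cauchy--Schwarz in $(I,J,J',K)$, the first sum has modulus at most
\[
 \sum_{I,J'}\sum_{J,K}\|Y_{IJ'}v_{JK}\|^2\le b_k^2 .
\]
In the second sum, give different names to the internal symbols of the two copies of $Y$. Then $[Y_{IJ},Y_{IJ'}]$ is a single commutator. The symbols in $I$ and $J$ occur twice in $[Y_{IJ},Y_{IJ'}]v_{JK}$, and those in $J'$ and $K$ occur once. Thus $\sum_{I,J}[Y_{IJ},Y_{IJ'}]v_{JK}$ belongs to $\mathcal W_{k+1}$, and the second sum has modulus at most $a_{k+1}a_k$.

Words of length zero have squared norm at most $1\le a_{k+1}a_k$. Taking the supremum, we obtain
\[
 a_{k+1}^2\le b_k^2+a_{k+1}a_k\le a_{k+1}(b_k+a_k).\qedhere
\]
\end{proof}

\subsection{Commutators in random directions}
For $g\in\R^n$ write $X(g)=\sum_{j=1}^ng_jX_j$. If $g$ is a standard Gaussian vector, then
\begin{equation}\label{eq:gauss}
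 \E\|X(g)x\|^2=\sum_{j=1}^n\|X_jx\|^2,\qquad x\in\HH^\infty.
\end{equation}
We also need a multilinear estimate. Choose $g^1,\dots,g^m$, with repetitions allowed, from a family of independent standard Gaussian vectors. Let $c=(c_{i_1\dots i_m})$ take values in a Hilbert space. Then
\begin{equation}\label{eq:wick}
 \Big(\E\Big\|\sum c_{i_1\dots i_m}g^1_{i_1}\cdots g^m_{i_m}\Big\|^2\Big)^{1/2}
 \le\sqrt{m!}\,\sum_\sigma\|\operatorname{tr}_\sigma c\| .
\end{equation}
Here $\sigma$ runs over all sets of disjoint pairs in $\{1,\dots,m\}$, including the empty set. The family $\operatorname{tr}_\sigma c$ is obtained by identifying the two indices in each pair and summing over them.

To see this, use Wick's formula \cite[Chapter~3]{Janson}. It writes the random sum as a sum over those $\sigma$ that pair equal Gaussian vectors. The term for $\sigma$ is $\operatorname{tr}_\sigma c$ summed against the Wick product of the $r$ unpaired factors. Its second moment is a sum of at most $r!$ inner products of $\operatorname{tr}_\sigma c$ with copies of itself with permuted indices. Each is at most $\|\operatorname{tr}_\sigma c\|^2$ in modulus, which proves \eqref{eq:wick}.

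\begin{lemma}\label{lem:flow}
Let $\varepsilon=1/(2s)$. For $k\ge0$ and $0<\tau\le1$,
\[
 b_k\le C_s\big((k+1)\tau^{\varepsilon-1}a_k+\tau a_{k+2}\big).
\]
\end{lemma}

\begin{proof}
Fix $v\in\mathcal W_k$ and a commutator $Y=(Y_I)$ with $d\le s$ letters. Elements of $\g$ act on $v$ componentwise. Attach an independent standard Gaussian vector $g^j$ to each index symbol $j$ of $Y$, and replace every letter $X_j$ by $X(g^j)$. The letters $X_0$ are unchanged. Call the resulting letters $Z_1,\dots,Z_d$ and their bracket $Z\in\g$.

Averaging $Z$ over the Gaussian vectors attached to repeated symbols gives $\sum_Ig_IY_I$, where $g_I$ is the product of the Gaussian coordinates specified by $I$. The $g_I$ are orthonormal. By Jensen's inequality,
\begin{equation}\label{eq:first}
 \sum_{I,K}\|Y_Iv_K\|^2\le\E\|Zv\|^2 .
\end{equation}
The family $Z^2v$ has the form considered in \eqref{eq:wick}, with $m\le2s$. Each of its traces consists of two commutators applied to $v$, so it belongs to $\mathcal W_{k+2}$. Hence
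\begin{equation}\label{eq:second}
 (\E\|Z^2v\|^2)^{1/2}\le C_sa_{k+2}.
\end{equation}

We now estimate the flow of $Z$. In the free nilpotent Lie algebra of step $s$ on generators $e_1,\dots,e_d$, let $\mathbf Z$ be the bracket of these generators with the same arrangement as $Z$. The corresponding simply connected group is generated by the subgroups $\exp(\R e_r)$. Thus
\[
 \exp\mathbf Z=\exp(c_1e_{r_1})\cdots\exp(c_Ne_{r_N})
\]
for some integers $N,r_1,\dots,r_N$ and real numbers $c_1,\dots,c_N$. There are finitely many arrangements for each $s$, so $N$ and the $|c_l|$ are bounded in terms of $s$. The assignment $e_r\mapsto tZ_r$ integrates to a homomorphism into $G$. Consequently,
\[
 e^{t^dZ}=e^{tc_1Z_{r_1}}\cdots e^{tc_NZ_{r_N}},\qquad t>0.
\]
Since the factors are unitary,
\[
 \|e^{t^dZ}v-v\|\le\sum_{l=1}^N\|e^{tc_lZ_{r_l}}v-v\| .
\]
By the spectral theorem, the two kinds of terms satisfy
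\[
 \|e^{tcX(g)}v-v\|\le t|c|\,\|X(g)v\|,\qquad
 \|e^{tcX_0}v-v\|\le2(t|c|)^{1/2}\|V^{1/2}v\| .
\]
Take $t=\tau^{1/d}$, so that $t\le t^{1/2}\le\tau^\varepsilon$. Then \eqref{eq:gauss} and Lemma~\ref{lem:energy} give
\begin{equation}\label{eq:holder}
 (\E\|e^{\tau Z}v-v\|^2)^{1/2}\le C_s\tau^\varepsilon\mathcal E(v)
 \le C_s(k+1)\tau^\varepsilon a_k .
\end{equation}
Finally, Taylor's formula yields
\[
 \|Zv\|\le\tau^{-1}\|e^{\tau Z}v-v\|+\frac\tau2\|Z^2v\| .
\]
Take the $L^2$ norm in the Gaussian variables and use \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:holder}.
\end{proof}

\subsection{Closing the recursion}
We now prove Proposition~\ref{prop:bernstein}. Put
\[
 \rho_k=\frac{a_{k+1}}{a_k}\ge1,\qquad \Theta=\sup_{k\ge0}\frac{\rho_k}{(k+1)^{2s}} .
\]
We first check that $\Theta$ is finite. By \eqref{eq:span}, each of the finitely many elements $Y_I$ is a linear combination of $X_1,\dots,X_n$. Hence there is a number $\Lambda$ such that $\sum_I\|Y_Ix\|^2\le\Lambda^2\sum_j\|X_jx\|^2$ for all $Y$ and all $x\in\HH^\infty$. This number depends on the $X_j$ but not on $k$. Lemmas~\ref{lem:energy} and \ref{lem:decouple} give $\rho_k\le1+3\Lambda(k+1)$. Thus $\Theta<\infty$.

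Lemmas~\ref{lem:decouple} and \ref{lem:flow} provide $C\ge1$, depending only on $s$, such that
\[
 a_{k+1}\le C(k+1)\tau^{\varepsilon-1}a_k+C\tau a_{k+2},\qquad 0<\tau\le1 .
\]
With $\tau=(2C\rho_{k+1})^{-1}$, the last term equals $a_{k+1}/2$. We absorb it and use $2s(1-\varepsilon)=2s-1$ to obtain
\[
 \rho_k\le4C^2(k+1)\rho_{k+1}^{1-\varepsilon}
 \le4C^2(k+1)(k+2)^{2s-1}\Theta^{1-\varepsilon}
 \le2^{2s+1}C^2(k+1)^{2s}\Theta^{1-\varepsilon}.
\]
Hence $\Theta\le2^{2s+1}C^2\Theta^{1-\varepsilon}$. Since $\Theta$ is finite, it is at most $(2^{2s+1}C^2)^{2s}$, a bound that does not involve $\Lambda$. Finally,
\[
 a_k=\rho_0\cdots\rho_{k-1}\le\Theta^k(k!)^{2s}.
\]
This proves the proposition.\hfill\qedsymbol

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:schr}}\label{sec:riesz}

We begin with a lemma that turns $L^2$ estimates of all orders into $L^p$ estimates. We apply it first to an embedding, which gives the Riesz transform. We then apply it to the Riesz transform and to its adjoint, which gives the higher orders and the reverse inequalities.

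\subsection{An interpolation inequality for contraction semigroups}
All measure spaces are $\sigma$-finite. A nonnegative self-adjoint operator $A$ on $L^2$ is called \emph{admissible} if $e^{-tA}$ is contractive in every $L^q$ norm, $1\le q\le\infty$. We define the powers $A^z$ to be zero on $\ker A$. Cowling's theorem \cite{Cowling} (see also \cite{CaDr}) gives
\begin{equation}\label{eq:bip}
 \|A^{iy}\|_{q\to q}\le C_qe^{\pi|y|/2},\qquad y\in\R,\quad 1<q<\infty,
\end{equation}
with $C_q$ depending only on $q$.

\begin{lemma}\label{lem:interp}
Let $A$ and $B$ be admissible on $L^2(M_1)$ and $L^2(M_2)$, respectively. Let $T:L^2(M_1)\to L^2(M_2)$ be linear, with $\|Tf\|_q\le K_q\|f\|_q$ for all $1<q<\infty$. Suppose that, for every integer $N\ge1$ and every $\lambda>0$,
\begin{equation}\label{eq:hyp}
 \|B^NTf\|_2\le D_N\lambda^N\|f\|_2\qquad\text{whenever }f=\one_{(\lambda/2,\lambda]}(A)f .
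\end{equation}
Then for each $\alpha>0$ there is a bounded operator $T_\alpha:L^2(M_1)\to L^2(M_2)$, vanishing on $\ker A$, such that
\begin{equation}\label{eq:intertwine}
 B^\alpha Tu=T_\alpha A^\alpha u,\qquad u\in\Dom(A^\alpha)\cap(\ker A)^\perp .
\end{equation}
For $1<p<\infty$ we have $\|T_\alpha f\|_p\le C\|f\|_p$, where $C$ depends only on $p$, $\alpha$ and the constants $K_q$ and $D_N$.
\end{lemma}

\begin{proof}
Choose $N$ so large that $\theta=\alpha/N<2\min\{1/p,1-1/p\}$. Then $1/p=(1-\theta)/q+\theta/2$ for some $1<q<\infty$. Let $E_j$ and $F_j$ be the spectral projections of $A$ and $B$ for $(2^{j-1},2^j]$. Take $f$ in the sum of finitely many of the ranges of the $E_j$, and $h$ in the sum of finitely many of the ranges of the $F_l$. The function
\[
 \Phi(z)=\langle TA^{-z}f,B^{\bar z}h\rangle
\]
is entire and bounded on the strip $0\le\operatorname{Re}z\le N$. On the left boundary, $|\Phi|\le K_2\|f\|_2\|h\|_2$. By \eqref{eq:hyp} with exponent $N+1$,
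\[
 \|F_lTE_j\|_{2\to2}\le C\min\{1,2^{(N+1)(j-l)}\}.
\]
On the right boundary this gives
\[
 |\Phi(z)|\le C\sum_{j,l}2^{-|j-l|}\|E_jf\|_2\|F_lh\|_2\le C\|f\|_2\|h\|_2 .
\]
By the three lines theorem and density, $\Phi(z)=\langle T_zf,h\rangle$ for a uniformly bounded family of operators $T_z$ on $L^2$. We take $T_z$ to vanish on $\ker A$ and to have range orthogonal to $\ker B$. The family is weakly continuous on the closed strip and holomorphic inside.

We have $T_{iy}=B^{iy}TA^{-iy}$, so \eqref{eq:bip} gives $\|T_{iy}\|_{q\to q}\le C_q^2K_qe^{\pi|y|}$. Stein's interpolation theorem \cite{Stein56} now gives the $L^p$ bound for $T_\alpha$.

For $u$ as in \eqref{eq:intertwine}, spectral truncation gives $\langle T_\alpha A^\alpha u,h\rangle=\langle Tu,B^\alpha h\rangle$ for the above vectors $h$. Both sides vanish for $h\in\ker B$. Together these vectors span a core for $B^\alpha$, and \eqref{eq:intertwine} follows.
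\end{proof}

\subsection{Recovering the gradients}\label{sec:gradients}
We return to the setting \eqref{eq:span}, now with $\HH=L^2(M)$. Assume that every operator $\pi(x)$ preserves all $L^q$ norms, and that $V$ is multiplication by a nonnegative function. We prove that, for $u\in\HH^\infty$,
\begin{align}
 \|\nabla^ku\|_p+\|V^{k/2}u\|_p&\le C_{p,k,s}\|L^{k/2}u\|_p,\label{eq:upper}\\
 \|L^{k/2}u\|_p&\le C_{p,k,s}\|\nabla^ku\|_p\qquad\text{if }V=0.\label{eq:lower}
\end{align}
The norms are allowed to be infinite.

Each $e^{tX_j^2}$ is a Gaussian average of the isometries $e^{rX_j}$, and $e^{-tV}$ is a contraction on every $L^q$. By the Trotter product formula, $L$ is admissible. Vectors in $\ker L$ are smooth and have zero energy, so they are annihilated by $V$ and by all $X_j$. We may therefore discard the component of $u$ in $\ker L$ whenever necessary.

\medskip
\noindent\textit{The potential.}
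Apply Lemma~\ref{lem:interp} with $A=L$, $B=V$ and $T=I$. Condition \eqref{eq:hyp} is Proposition~\ref{prop:bernstein} for the word $X_0^Nf$. With $\alpha=k/2$ we obtain the bound for $V^{k/2}u$ in \eqref{eq:upper}.

\medskip
\noindent\textit{The first order.}
Let $\widetilde M=\R^n\times M$, where $\R^n$ carries the standard Gaussian measure. Define
\[
 (Jf)(g,\cdot)=f,\qquad (U_tF)(g,\cdot)=e^{tX(g)}F(g,\cdot).
\]
The map $J$ and the strongly continuous unitary group $U_t$ preserve all $L^q$ norms. Let $D$ be the generator of $U_t$. Then $-D^2$ is admissible, since its semigroup is a Gaussian average of $U_t$. For smooth $f$ we have $(D^mJf)(g,\cdot)=X(g)^mf$. If $f\in\HH_\lambda$, then \eqref{eq:wick} and Proposition~\ref{prop:bernstein} give
\[
 \|D^{2N}Jf\|_2\le C_{N,s}\lambda^N\|f\|_2 .
\]
Thus Lemma~\ref{lem:interp} applies with $A=L$, $B=-D^2$, $T=J$ and $\alpha=1/2$. It gives $|D|Ju=T_{1/2}L^{1/2}u$, with $\|T_{1/2}\|_{q\to q}\le C_{q,s}$ for all $1<q<\infty$.

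By the spectral theorem, $D=S|D|$, where
\[
 S=\lim_{\delta\downarrow0}\frac1\pi\int_{\delta<|t|<1/\delta}U_t\,\frac{\dif t}{t}
\]
strongly in $L^2$. Transference of the truncated Hilbert transforms \cite{CW} gives $\|S\|_{q\to q}\le C_q$. Hence $R=ST_{1/2}$ vanishes on $\ker L$ and satisfies
\begin{equation}\label{eq:riesz}
 RL^{1/2}u=X(g)u\quad(u\in\HH^\infty),\qquad
 \|R\|_{q\to q}+\|R^*\|_{q\to q}\le C_{q,s}\quad(1<q<\infty).
\end{equation}

\medskip
\noindent\textit{Commuting with powers of $L$.}
Let $\widetilde L$ be the operator $L$ acting in the second variable of $\widetilde M$. It is admissible. If $f=\one_{(\lambda/2,\lambda]}(L)f$, then
\[
 \|\widetilde L^NRf\|_2^2=\sum_j\|L^NX_jL^{-1/2}f\|_2^2\le C_{N,s}\lambda^{2N}\|f\|_2^2 .
\]
Indeed, expanding $L^NX_j$ gives $2^N$ words of weight $2N+1$, and Proposition~\ref{prop:bernstein} applies to each. Use Lemma~\ref{lem:interp} with $A=L$, $B=\widetilde L$ and $T=R$, and insert $L^{1/2}u$ in \eqref{eq:intertwine}. Together with \eqref{eq:riesz} for $\alpha=0$, this gives
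\begin{equation}\label{eq:shift}
 \big(\E\|L^\alpha X(g)u\|_p^p\big)^{1/p}\le C_{p,\alpha,s}\|L^{\alpha+1/2}u\|_p,
 \qquad u\in\HH^\infty,\quad\alpha\ge0 .
\end{equation}

Now suppose that $V=0$. For $F\in L^2(\widetilde M)$ put $F_j=\E(g_jF)$, so that $\sum_j\|F_j\|_2^2\le\|F\|_2^2$. If all $F_j$ are smooth, then \eqref{eq:riesz} gives
\[
 \langle R^*F,L^{1/2}w\rangle=\sum_j\langle F_j,X_jw\rangle,\qquad w\in\HH^\infty .
\]
Since $\HH^\infty$ is a core for $L^{1/2}$, it follows that
\begin{equation}\label{eq:div}
 L^{1/2}R^*F=-\sum_jX_jF_j .
\end{equation}
If $F=\one_{(\lambda/2,\lambda]}(\widetilde L)F$, then $F_j\in\HH_\lambda$. Proposition~\ref{prop:bernstein}, with the index of $(F_j)$ summed, gives
\[
 \Big\|L^m\sum_jX_jF_j\Big\|_2\le C_{m,s}\lambda^{m+1/2}\|F\|_2,\qquad m=0,1,2,\dots
\]
By Cauchy--Schwarz, the cases $m=N-1$ and $m=N$ imply $\|L^NR^*F\|_2\le C_{N,s}\lambda^N\|F\|_2$. Thus Lemma~\ref{lem:interp} applies with $A=\widetilde L$, $B=L$ and $T=R^*$.

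Take $F=X(g)u$ with $u\in\HH^\infty$. By skew-symmetry each $X_ju$ is orthogonal to $\ker L$, so $F\perp\ker\widetilde L$. By \eqref{eq:div}, $L^{1/2}R^*F=Lu$. Since $R^*F\perp\ker L$, this means that $R^*F=L^{1/2}u$. We conclude that
\begin{equation}\label{eq:shiftback}
 \|L^{\alpha+1/2}u\|_p\le C_{p,\alpha,s}\big(\E\|L^\alpha X(g)u\|_p^p\big)^{1/p},
 \qquad u\in\HH^\infty,\quad\alpha\ge0,
\end{equation}
where the case $\alpha=0$ again follows from \eqref{eq:riesz}.

\medskip
\noindent\textit{Higher orders.}
Let $g^1,\dots,g^k$ be independent standard Gaussian vectors. For fixed values of these vectors, $X(g^{m+2})\cdots X(g^k)u$ is smooth. Apply \eqref{eq:shift} to it with $\alpha=m/2$ and $g=g^{m+1}$, for $m=0,\dots,k-1$, and integrate in the remaining variables. This gives
\[
 \E\|X(g^1)\cdots X(g^k)u\|_p^p\le C_{p,k,s}\|L^{k/2}u\|_p^p .
\]
When $V=0$, \eqref{eq:shiftback} gives the reverse inequality in the same way. All moments of a Gaussian polynomial of degree $k$ are comparable, with constants independent of the number of variables \cite{Janson}. Hence, pointwise on $M$,
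\[
 \E|X(g^1)\cdots X(g^k)u|^p\simeq_{p,k}|\nabla^ku|^p .
\]
This completes the proof of \eqref{eq:upper} and \eqref{eq:lower}.

\subsection{The estimates on test functions}\label{sec:test}
For Theorem~\ref{thm:main}, take $\pi(x)f(m)=f(mx)$ and $X_0=0$, so that $L=\Delta$. This operator is essentially self-adjoint on $\HH^\infty$ \cite{Jorgensen}. The space $C_c^\infty(M)$ is dense in $L^2$, is invariant under $\pi$, and consists of smooth vectors. It is therefore dense in $\HH^\infty$ \cite{Poulsen}, and so it is a core for $L$.

For Theorem~\ref{thm:schr}, let $\mathcal P_d$ be the space of real polynomials of degree at most $d$. The group $G=\R^n\ltimes\mathcal P_d$ has step at most $d+1$. It acts on $L^2(\R^n)$ by the operators $f\mapsto e^{iP}f(\cdot+y)$, which preserve all $L^q$ norms. Its Lie algebra contains $X_j=\partial_j-iP_j$ and $X_0=iV$. The space $C_c^\infty(\R^n)$ consists of smooth vectors and is a core for $L$ \cite{LS}.

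In both cases it remains to remove the spanning assumption. Choose a basis $W_1,\dots,W_r$ of $\g$. For $0<\delta\le1$ the family
\[
 X_1,\dots,X_n,\ \delta W_1,\dots,\delta W_r
\]
satisfies \eqref{eq:span}. Let $L_\delta$ and $\nabla_\delta$ be the associated operators. Estimates \eqref{eq:upper} and \eqref{eq:lower} hold for them with constants independent of $r$ and $\delta$. For a test function $f$ it is clear that $\|\nabla_\delta^kf\|_p\to\|\nabla^kf\|_p$ as $\delta\to0$. We show that $L_\delta^{k/2}f\to L^{k/2}f$ in $L^p$.

For every test function $w$ we have $L_\delta w\to Lw$ in all $L^q$. Convergence on a core for $L$ implies $e^{-tL_\delta}w\to e^{-tL}w$ in $L^2$. These functions are bounded in $L^1\cap L^\infty$, so they also converge in $L^p$. In the formula
\begin{equation}\label{eq:sqrt}
 L_\delta^{1/2}w=\frac1{2\sqrt\pi}\int_0^\infty(w-e^{-tL_\delta}w)\,\frac{\dif t}{t^{3/2}},
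\end{equation}
we have $\|w-e^{-tL_\delta}w\|_p\le\min\{t\|L_\delta w\|_p,2\|w\|_p\}$. Dominated convergence gives $L_\delta^{1/2}w\to L^{1/2}w$ in $L^p$.

Finally, $L_\delta^mf$ is a polynomial in $\delta$ whose coefficients are test functions and whose constant term is $L^mf$. This gives the required convergence for $k=2m$. Applying the preceding paragraph to each coefficient gives it for $k=2m+1$. Theorems~\ref{thm:main} and \ref{thm:schr} follow.\hfill\qedsymbol

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

\subsection{Necessity of a bound on the step}
Sufficiency in part (a) is contained in Theorem~\ref{thm:main}. Conversely, suppose that \eqref{eq:R} holds with a constant $K$ for all the metrics in question. Formula \eqref{eq:sqrt}, applied to $\Delta$, gives $\|\Delta^{1/2}f\|_p\le2(\|f\|_p+\|\Delta f\|_p)$. Let $G\in\mathcal G$, $X,Y\in\g$ and $h>0$. Use the metric defined by the spanning family $X,hY,\delta W_1,\dots,\delta W_r$ and let $\delta\to0$. We obtain
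\begin{equation}\label{eq:two}
 \|hYf\|_p\le2K\big(\|f\|_p+\|(X^2+h^2Y^2)f\|_p\big),\qquad f\in C_c^\infty(G).
\end{equation}

Zelmanov's theorem \cite{Zelmanov} states that a Lie algebra in characteristic zero satisfying $(\ad X)^m=0$ for all $X$ is nilpotent, with step bounded in terms of $m$. Suppose that the steps in $\mathcal G$ are unbounded. Then for arbitrarily large $m\ge1$ we can choose $G$, $X$ and $Y$ such that the vectors $Y_j=(\ad X)^jY$ satisfy $Y_m\ne0$ and $Y_{m+1}=0$.

The vectors $Y_0,\dots,Y_m$ form a Jordan chain, so they are linearly independent. If $X$ belonged to their span, then $[X,X]=0$ would force $X=cY_m=c[X,Y_{m-1}]$ with $c\ne0$. This is impossible because $\ad Y_{m-1}$ is nilpotent. Hence, for any real polynomial $P$ of degree at most $m$, there is $\ell\in\g^*$ with
\[
 \ell(X)=0,\qquad \ell(e^{x\ad X}Y)=P(x)\quad(x\in\R).
\]

Choose a linear complement $\mathfrak w$ of $\R X$ in $\g$. The map $(W,x)\mapsto\exp(W)\exp(xX)$ is a diffeomorphism from a neighbourhood of $\{0\}\times[-2,2]$ in $\mathfrak w\times\R$ onto its image. In these coordinates $X=\partial_x$, and the density of Haar measure is independent of $x$. The function $\varphi(W,x)=\ell(W)$ satisfies $X\varphi=0$, and its differential at the identity is $\ell$. Since
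\[
 \exp(xX)\exp(tY)=\exp(te^{x\ad X}Y)\exp(xX),
\]
we have $(Y\varphi)(0,x)=P(x)$.

Insert $f=e^{i\varphi/h}b(W)u(x)$ in \eqref{eq:two}, where $u\in C_c^\infty(-2,2)$ and $b$ is a test function supported near $0$. Letting $h\to0$ gives
\[
 \|(Y\varphi)bu\|_p\le2K\big(\|bu\|_p+\|b\,(u''-(Y\varphi)^2u)\|_p\big).
\]
Normalize $b$ in $L^p$ and shrink its support to $0$. This yields the one-dimensional inequality
\begin{equation}\label{eq:oned}
 \|Pu\|_{L^p(\R)}\le2K\big(\|u\|_{L^p(\R)}+\|u''-P^2u\|_{L^p(\R)}\big).
\end{equation}
Since $m$ is arbitrarily large, \eqref{eq:oned} holds for all real polynomials. By uniform approximation it holds for all real continuous $P$ on $[-2,2]$.

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For $0<\eta<1$ take
\[
 w=1+\sqrt{x^2+\eta^2},\qquad P=\sqrt{w''/w},\qquad u=\chi w .
\]
Then $u''-P^2u=\chi''w+2\chi'w'$, so the right side of \eqref{eq:oned} is bounded as $\eta\to0$. On $[-\eta,\eta]$ we have $Pu\ge c\eta^{-1/2}$. The left side is thus at least $c\eta^{1/p-1/2}$, which is unbounded because $p>2$. This contradiction proves (a).

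\subsection{Failure of uniform gradient domination}
Consider the group $\R^n\times\R^m\times\R^{n\times m}$ of step two with product
\[
 (x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\otimes y').
\]
Give it the metric with orthonormal left-invariant frame
\[
 \partial_{x_i},\qquad\partial_{y_j}+\sum_ix_i\partial_{z_{ij}},\qquad\partial_{z_{ij}} .
\]
Suppose that \eqref{eq:GE} holds with the same $C_0$ for all $n$ and $m$. It implies $2t|\nabla e^{-t\Delta}f|^2\le C_0e^{-t\Delta}(|f|^2)$; see \cite[proof of Lemma~2.1]{CDLY}. In particular,
\begin{equation}\label{eq:lip}
 \|\nabla e^{-\Delta/2}f\|_\infty\le\sqrt{C_0}\,\|f\|_\infty .
\end{equation}

Fix $0<\delta<C_0^{-1/2}$. The diffusion with generator $-\Delta/2$ started at $(\xi e_1,0,0)$ is
\[
 x(t)=\xi e_1+B(t),\qquad y(t)=B'(t),\qquad z(t)=\int_0^tx(r)\otimes\dif B'(r)+B''(t),
\]
where $B$, $B'$ and $B''$ are independent standard Brownian motions. We realize them for all $n$ and $m$ on one probability space. Write $\E_\xi$ for expectation with starting parameter $\xi\in\{0,\delta\}$. Call a function $S$ of these paths \emph{stable} if
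\[
 |\E_\delta F(S)-\E_0F(S)|\le\delta\sqrt{C_0}\,\|F\|_\infty
\]
for every bounded continuous $F$. Stability is preserved by continuous maps, and by limits in probability under both laws. By \eqref{eq:lip}, the endpoint $(x(1),y(1),z(1))$ is stable. We show that the starting point can be recovered from it in the limit of large dimension.

Given the path $x$, the columns of $z(1)$ are independent centred Gaussian vectors with covariance $Q+I$, where
\[
 Q=\int_0^1x(t)x(t)^{\mathsf T}\,\dif t .
\]
Thus $m^{-1}z(1)z(1)^{\mathsf T}\to Q+I$ almost surely as $m\to\infty$, and $(x(1),Q)$ is stable for each $n$.

Put $\beta(t)=\langle x(t),e_1\rangle$ and $\kappa_n(t,t')=n^{-1}\langle x(t),x(t')\rangle$. By the law of large numbers in $C([0,1]^2)$, almost surely $\kappa_n(t,t')\to\min\{t,t'\}$ uniformly. Hence, for every $k\ge1$,
\[
 n^{-k}\langle e_1,Q^kx(1)\rangle
 =\int_{[0,1]^k}\beta(t_1)\kappa_n(t_1,t_2)\cdots\kappa_n(t_k,1)\,\dif t_1\cdots\dif t_k
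 \longrightarrow\int_0^1\beta(t)q_k(t)\,\dif t,
\]
where $q_1(t)=t$ and $q_{k+1}(t)=\int_0^1\min\{t,t'\}q_k(t')\,\dif t'$. Since $q_{k+1}''=-q_k$ and $q_{k+1}(0)=0$, the function $q_k$ is an odd polynomial of degree $2k-1$. These polynomials span a dense subspace of $L^2(0,1)$.

Any finite linear combination of the quantities on the left is a continuous function of $(x(1),Q)$. It follows that $\int_0^1\beta q\,\dif t$ is stable for every $q$ in the span of the $q_k$, and then for every real $q\in L^2(0,1)$. Take $q=\eta^{-1}\one_{[0,\eta]}$ and let $\eta\to0$. We find that $\beta(0)=\xi$ is stable. Choosing $0\le F\le1$ with $F(0)=0$ and $F(\delta)=1$ gives $1\le\delta\sqrt{C_0}$, contrary to the choice of $\delta$. This proves (b).\hfill\qedsymbol

\end{document}
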